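# On the rate of escape of the most visited sites of stable Lévy processes and recurrent random walks

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every strictly stable Lévy process of index $1<\alpha\le2$, symmetric or not, the most visited site is shown to stay eventually beyond $t^{1/\alpha}(\log t)^{-\gamma}$ if and only if $\gamma>1$. It is also shown to tend to infinity for every recurrent Lévy process with continuous local times and for every non-constant recurrent random walk on $\mathbb Z^d$. The proofs use Itô's excursion measure in place of a Ray–Knight theorem.

## 1 Introduction

One-dimensional Brownian motion is recurrent, yet the point at which its local time is largest tends to infinity. Bass–Griffin [7] discovered this, together with its counterpart for simple random walk, a subject opened by Erdős–Révész [13]. The rate is now known: the most visited site eventually stays beyond $t^{1/2}(\log t)^{-\gamma}$ exactly when $\gamma>1$ (Lifshits–Shi [14], Bass [5]).

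For symmetric stable processes, Bass–Eisenbaum–Shi [6] obtained the lower bound $t^{1/\alpha}(\log t)^{-\gamma}$ for $\gamma>9/(\alpha-1)$. To our knowledge, the critical exponent has remained unknown for every $\alpha<2$, and even the escape to infinity has remained open for non-symmetric stable processes. The existing proofs rely on Ray–Knight theorems, which require continuous paths or symmetry.

Our purpose is to settle these questions. We prove two things:

(i) the critical exponent is $\gamma=1$ for every strictly stable process of index $1<\alpha\le 2$ (Theorem 5.1);

(ii) the escape to infinity needs no scaling, symmetry or moment assumption, for Lévy processes or for random walks (Theorems 6.1 and 6.2).

The method comes from the study of first hitting times of points by K. Yano, Y. Yano and Yor [18]. There the Itô measure of the excursions which hit given points is computed from resolvent densities and from the harmonic function of the killed process. We use these ideas to bound the cost of deleting a few excursions at every scale. Such a deletion lowers the local time everywhere except at the origin, and this reduces the problem to counting disjoint events.

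The plan is as follows. Section 2 fixes the setting. Section 3 treats excursions which hit a finite set. Section 4 contains the main estimate. Section 5 applies it to stable processes, and Section 6 to general Lévy processes and random walks. A chaining argument is left to the Appendix.

## 2 Preliminaries: local times and most visited sites

### 2.1 The processes considered

Let $X$ be a Lévy process on a group $G$, with law $P_x$ when started at $x$, and write $P=P_0$. We treat two cases together.

**(A)** $G=\mathbb R$. The process $X$ is recurrent and not compound Poisson, $0$ is regular for itself, and the occupation densities $L(t,x)$ are jointly continuous.

**(B)** $G=\mathbb Z^d$ and $X_t=S_{\Pi_t}$, where $S$ is an irreducible recurrent random walk and $\Pi$ is an independent Poisson process of rate one. Here $L(t,x)$ is the time spent at $x$ up to time $t$.

The facts recalled in this subsection and in Section 3.1 are found in [8, Chaps. II, IV, V] for case (A), and are elementary in case (B).

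Put $T_F=\inf\{t\ge0:X_t\in F\}$ and $T_x=T_{\{x\}}$. Almost surely $T_x<\infty$ and $L(\infty,x)=\infty$. For $q>0$, the resolvent density
$$u_q(y-x)=E_x\int_0^\infty e^{-qt}\,d_tL(t,y)$$
is finite, and it is continuous in case (A). We write
$$\varphi_q(x)=E_x[e^{-qT_0}]=\frac{u_q(-x)}{u_q(0)},\qquad h_q(x)=u_q(0)-u_q(-x)=u_q(0)\{1-\varphi_q(x)\}.$$

### 2.2 Most visited sites

For $t>0$, set
$$L^*(t)=\max_xL(t,x),\qquad \mathcal V(t)=\{x:L(t,x)=L^*(t)\}.$$
The function $L^*$ is continuous and increases to infinity. The set $\mathcal V(t)$ of *most visited sites* is compact and non-empty. We denote by $\underline V(t)$ and $\overline V(t)$ the least and the greatest value of $|x|$ on it.

The following result is needed only for Theorem 6.1.

**Theorem 2.1** (Barlow [3]; see also Barlow–Hawkes [4]). *In case (A), let $N(I,a)$ be the number of balls of radius $a$ needed to cover a compact interval $I$ in the metric $\{h_1(x-y)+h_1(y-x)\}^{1/2}$. Then $\int_0^1\sqrt{\log N(I,a)}\,da<\infty$.*

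## 3 Excursions which hit a finite set

### 3.1 Itô's measure

Let $\tau_s=\inf\{t:L(t,0)>s\}$. The excursions $(e_s)$ away from $0$ form a Poisson point process. We denote its characteristic measure by $\mathbf n$ and the lifetime by $\zeta$. In case (B), $\mathbf n$ is the sum over $x\ne0$ of $P(S_1=x)$ times the law under $P_x$ of the path killed at $T_0$. We have
$$\mathbf n[1-e^{-q\zeta}]\le 1/u_q(0),\tag{3.1}$$
with equality in case (A).

If $F$ is finite and non-empty and $0\notin F$, then $L(T_F,0)$ is exponential under $P$, with parameter $\mathbf n(T_F<\zeta)\in(0,\infty)$. We define $R(0)=0$ and
$$R(x)=E[L(T_x,0)]=\frac1{\mathbf n(T_x<\zeta)},\qquad x\neq0.$$

### 3.2 A maximal inequality

**Proposition 3.1.** *The following statements hold.*

(i) *$R(-x)=R(x)$ and $R(x+y)\le R(x)+R(y)$.*

(ii) *$R(x)\to\infty$ as $|x|\to\infty$.*

(iii) *In case (A), $R$ is continuous, and Theorem 2.1 holds also for the metric $\sqrt{R(x-y)}$.*

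(iv) *For every finite non-empty set $F\not\ni0$,*
$$\mathbf n(T_F<\zeta)\le \frac4{\min_F R}.\tag{3.2}$$

**Remark 3.2.** For symmetric stable processes $R=2h$, where $h=\lim_{q\to0}h_q$; see [18, Prop. 5.10]. In that case (3.2) is essentially Doob's inequality for the harmonic transform of $\mathbf n$ in [18, Thm. 4.2]. Without symmetry, $h(x)$ and $h(-x)$ need not be comparable. We deal with this by writing down hitting equations for finitely many points, as in [18, Prop. 5.4].

*Proof of Proposition 3.1.* (i) Put $g_q(F)=E\int_0^{T_F}e^{-qt}d_tL(t,0)$ and $R_q(x)=g_q(\{x\})$. Then $R_q\uparrow R$ as $q\downarrow0$. By the strong Markov property,
$$R_q(x)=u_q(0)\{1-\varphi_q(x)\varphi_q(-x)\}\le h_q(x)+h_q(-x).\tag{3.3}$$
Thus $R_q$ is even. It is subadditive because $\varphi_q(x+y)\ge\varphi_q(x)\varphi_q(y)$. Let $q\downarrow0$.

(ii) We have $\mathbf n(T_x<\zeta)\le\mathbf n(\sup|e|\ge|x|)$. This tends to zero, since $\mathbf n(\sup|e|\ge1)<\infty$ and every excursion is bounded.

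(iii) Separate the excursions which hit $x$ from the others, as in [18, Prop. 3.3]. This gives
$$\frac1{R_1(x)}=\mathbf n(T_x<\zeta)+\mathbf n[1-e^{-\zeta};T_x\ge\zeta]\le\frac1{R(x)}+\frac1{u_1(0)}.$$
By (3.3), we obtain $R(x)\le2\{h_1(x)+h_1(-x)\}$ whenever the expression in braces is at most $u_1(0)/2$. This proves the entropy bound and continuity at $0$. Continuity elsewhere follows from (i).

(iv) We first show that
$$\mathbf n(T_F<\zeta)=\mathbf n(T_{-F}<\zeta).\tag{3.4}$$
For $x,y\in F$, put
$$\pi(x)=E[e^{-qT_F};X_{T_F}=x],\qquad \pi'(y)=E[e^{-qT_{-F}};X_{T_{-F}}=-y].$$
The strong Markov property gives
$$u_q(y)=\sum_{x\in F}\pi(x)u_q(y-x),\qquad u_q(-x)=\sum_{y\in F}\pi'(y)u_q(y-x).$$
It also gives
$$g_q(F)=u_q(0)-\sum_x\pi(x)u_q(-x),\qquad g_q(-F)=u_q(0)-\sum_y\pi'(y)u_q(y).$$
Both of the last two sums equal $\sum_{x,y}\pi(x)\pi'(y)u_q(y-x)$. Hence $g_q(F)=g_q(-F)$, and (3.4) follows as $q\downarrow0$.

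Next, the strong Markov property of $\mathbf n$ and (3.1) yield, for every finite $F\not\ni0$,
$$\mathbf n[h_q(e(T_F));T_F<\zeta]=u_q(0)\,\mathbf n[1-e^{-q(\zeta-T_F)};T_F<\zeta]\le1.\tag{3.5}$$

Let $0<b<\min_FR$, and take $q$ so small that $R_q>b$ on $F$. By (3.3), $F=F_1\cup F_2$, where $h_q\ge b/2$ on $F_1$ and on $-F_2$. By (3.5) and (3.4), $\mathbf n(T_{F_i}<\zeta)\le2/b$ for $i=1,2$. Letting $b\uparrow\min_FR$ completes the proof. ∎

### 3.3 Local times at the inverse local time

Put $Z_s(x)=L(\tau_s,x)$. For $x\ne0$, this is the sum of the local times at $x$ of the excursions $e_v$, $v\le s$.

**Lemma 3.3.** *For $x\ne0$ and $b,z>0$,*
$$P\Big(\sup_{s\le b}\{s-Z_s(x)\}\ge z\Big)\le\exp\Big(-\frac{z^2}{4bR(x)}\Big).\tag{3.6}$$

*Proof.* Excursions which hit $x$ occur at rate $1/R(x)$. Each contributes an exponential local time of mean $R(-x)=R(x)$. Hence, for $\theta>0$,
$$E[e^{\theta(s-Z_s(x))}]=\exp\Big(\frac{s\theta^2R(x)}{1+\theta R(x)}\Big)\le e^{s\theta^2R(x)}.$$
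Apply Doob's inequality with $\theta=z/(2bR(x))$. ∎

In case (A), let $I$ be a compact interval containing $0$, and let $\Delta(I)$ be its diameter in the metric $\sqrt{R(x-y)}$. Let $N_k$ be the least number of closed balls of radius $2^{-k}\Delta(I)$, centred in $I$, which cover $I$. Set
$$D(I)=\Delta(I)\sum_{k\ge0}2^{-k}\sqrt{\log N_{k+1}}.$$
This is finite by Proposition 3.1 (iii). The next estimate goes back to Barlow [2]. We prove it in the Appendix.

**Lemma 3.4.** *In case (A), let $b>0$ and $u\ge1$. With probability at least $1-4e^{-u^2}$,*
$$\sup_{t\ge0,\ x\in I}|L(t,x)\wedge b-L(t,0)\wedge b|\le8\sqrt b\,\{D(I)+u\Delta(I)\}.$$

## 4 The probability that the origin is nearly a most visited site

### 4.1 The main estimate

Let $A\subset G$ be a finite set with $J\ge2$ elements. Put
$$\Gamma=(A-A)\setminus\{0\},\qquad \rho_-=\min_\Gamma R,\qquad\rho_+=\max_\Gamma R.$$
Let $r>0$ and $K\ge2$ satisfy
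$$J\le e^K,\qquad \rho_+\le e^K\rho_-,\qquad \rho_+\le \frac r{100K^4},\tag{4.1}$$
and define $a(x)=\sqrt{rR(x)}/K$. We record that
$$\#\Gamma<e^{2K},\qquad \frac{a(x)}{R(x)}\ge10K,\qquad a(x)\le\frac r{10K^3}\qquad(x\in\Gamma).\tag{4.2}$$
In this section $C$ denotes absolute constants.

**Theorem 4.1.** *In cases (A) and (B), under (4.1),*
$$P\Big(\exists t:\ \tfrac r2\le L(t,0)\le2r\ \text{ and }\ L(t,x)\le L(t,0)+a(x)\ \text{ for all }x\in\Gamma\Big)\le\frac{CK^3}J.\tag{4.3}$$

The proof rests on two lemmas about a fixed level $s$. In the first, the origin leads by a margin.

**Lemma 4.2.** *For every $s>0$,*
$$p_s:=P\big(Z_s(x)<s-a(x)\text{ for all }x\in\Gamma\big)\le2/J.$$

*Proof.* For $y\in A$, let $Z^y$ be the field $Z$ constructed from the process $X_{T_y+\cdot}-y$. Let $H_y$ be the event that
$$L(T_y,y+x)\le a(x)\quad\text{and}\quad Z^y_s(x)<s-a(x)\qquad\text{for all }x\in\Gamma.$$

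By the strong Markov property at $T_{y+x}$, the variable $L(T_y,y+x)$ is stochastically dominated by an exponential variable of mean $R(x)$. By (4.2), the first family of inequalities therefore fails with probability at most $e^{2K}e^{-10K}\le1/2$. The second family is independent of the first and has probability $p_s$. Hence $P(H_y)\ge p_s/2$.

On $H_y$, when the local time at $y$ passes the level $s$, the local time at every other point of $A$ is less than $s$. So the $J$ events $H_y$ are disjoint, and $Jp_s/2\le1$. ∎

The second lemma reverses the sign of the margin at a bounded cost.

**Lemma 4.3.** *For $r/4\le s\le2r$,*
$$P\big(Z_s(x)\le s+2a(x)\text{ for all }x\in\Gamma\big)\le C/J.\tag{4.4}$$

*Proof.* Put $\theta_x=32a(x)/r$, which is less than $1$ by (4.2). For an excursion $e$, let $\theta(e)$ be the largest value of $\theta_x$ among the points $x\in\Gamma$ hit by $e$. Let $\theta(e)=0$ if there is no such point.

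Attach independent uniform variables $U_v$ to the excursions, and delete $e_v$ when $U_v<\theta(e_v)$. For $x\in\Gamma$, write $Z_s(x)=Z'_s(x)+Z''_s(x)$. Here $Z'$ comes from the remaining excursions and $Z''$ from the deleted ones.

*The effect of the deletion.* Every excursion which hits $x$ and has $U_v<\theta_x$ is deleted. So $Z''_s(x)$ is at least a variable distributed as $Z_{s\theta_x}(x)$. Since $s\theta_x\ge8a(x)$, (3.6) and (4.2) give
$$P\big(Z''_s(x)\le4a(x)\big)\le P\big(Z_{8a(x)}(x)\le 4a(x)\big)\le e^{-a(x)/(2R(x))}\le e^{-5K}.$$
Summing over $x\in\Gamma$, we see that the left-hand side of (4.4) is at most
$$P\big(Z'_s(x)<s-a(x)\text{ for all }x\in\Gamma\big)+e^{-3K}.\tag{4.5}$$

*The cost of the deletion.* The remaining excursions form a Poisson point process with characteristic measure $(1-\theta)\mathbf n$. The function $\theta$ vanishes outside a set of finite measure. Hence, up to level $s$, the law of this process has density
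$$W=e^{s\mathbf n[\theta]}\prod_{v\le s}(1-\theta(e_v))$$
with respect to the original law. By the exponential formula and Taylor's formula,
$$E[W^K]=\exp\big(s\,\mathbf n[(1-\theta)^K-1+K\theta]\big)\le\exp\big(\tfrac12K^2s\,\mathbf n[\theta^2]\big).$$

Let $M(e)$ be the largest value of $R$ at the points of $\Gamma$ hit by $e$, with $M(e)=0$ if there is none. Then $\theta^2=2^{10}M/(rK^2)$. By (3.2) and (4.1),
$$\mathbf n[M]=\int_0^{\rho_+}\mathbf n(M>b)\,db\le4+4\log\frac{\rho_+}{\rho_-}\le8K.$$
Thus $s\,\mathbf n[\theta^2]\le2^{14}/K$, and $E[W^K]^{1/K}\le C$.

By Hölder's inequality and Lemma 4.2, the probability in (4.5) is at most $C(2/J)^{1-1/K}$. Since $J^{1/K}\le e$ and $e^{-3K}\le1/J$, this proves (4.4). ∎

*Proof of Theorem 4.1.* Put $\delta=r/(16K^3)$. There are at most $32K^3$ integers $j$ with $r/4\le j\delta\le2r$. For each of them, let $\Omega_j$ be the event that
$$Z_{j\delta+v}(x)\ge Z_{j\delta}(x)+v-a(x)\qquad\text{for all }0\le v\le\delta,\ x\in\Gamma.$$
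Since $a(x)^2/(4\delta R(x))=4K$, Lemma 3.3 gives $P(\Omega_j^c)\le e^{-2K}\le1/J$.

Suppose that all the $\Omega_j$ occur, and let $t$ be as in (4.3). Put $s=L(t,0)$ and choose $j$ with $j\delta<s\le(j+1)\delta$. Then $r/4\le j\delta\le2r$. For $0\le v<s-j\delta$ we have $\tau_{j\delta+v}\le t$, and so
$$Z_{j\delta}(x)+v-a(x)\le L(t,x)\le s+a(x),\qquad x\in\Gamma.$$
Letting $v\uparrow s-j\delta$, we get $Z_{j\delta}(x)\le j\delta+2a(x)$ for all $x\in\Gamma$. It remains to apply Lemma 4.3 and to sum over $j$. ∎

**Remark 4.4.** The passage to inverse local times is due to Bass–Griffin [7]. The two lemmas have Gaussian ancestors. Molchan [16] used stationarity of increments to study the position of the maximum of fractional Brownian motion. Changing a barrier by a Cameron–Martin shift is a known device in persistence problems; see Aurzada–Dereich [1]. Here the deletion of excursions takes the place of that shift.

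### 4.2 Most visited sites in an interval

In case (A), for a compact interval $I$, define the event
$$B(r,I)=\{\exists t:\ r\le L^*(t)\le2r\ \text{ and }\ \mathcal V(t)\cap I\ne\emptyset\}.$$

**Corollary 4.5.** *Suppose that $0\in I$, that (4.1) holds, and that*
$$\rho_-\ge128K^2\{D(I)+\sqrt K\Delta(I)\}^2.\tag{4.6}$$
*Then $P(B(r,I))\le CK^3/J$.*

*Proof.* Apply Lemma 3.4 with $b=2r$ and $u=\sqrt K$. The exceptional event has probability at most $4/J$. By (4.6), the bound in that lemma is at most $\lambda:=\min_\Gamma a$, and $\lambda\le r/2$ by (4.2).

Outside the exceptional event, a time $t$ as in $B(r,I)$ satisfies $L^*(t)-\lambda\le L(t,0)\le2r$. Such a time has the properties in (4.3). ∎

## 5 Most visited sites of stable processes

### 5.1 The Brownian and symmetric cases

We first recall the known results, none of which is used below. Consider
$$\liminf_{t\to\infty}\frac{(\log t)^\gamma}{t^{1/\alpha}}\,\underline V(t).\tag{5.1}$$
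For Brownian motion, Bass–Griffin [7] proved that (5.1) is $0$ for $\gamma<1$ and $\infty$ for $\gamma>11$. Lifshits–Shi [14] identified the critical value $1$ and treated $\gamma=1$. A complete proof that (5.1) is infinite for all $\gamma>1$ is given in Bass [5].

For symmetric stable processes, Bass–Eisenbaum–Shi [6] proved that (5.1) is infinite for $\gamma>9/(\alpha-1)$. They compared local times with fractional Brownian motion by the Ray–Knight theorem of [11]. See Shi–Tóth [17] for a survey.

### 5.2 The critical exponent

Let $X$ be any strictly stable Lévy process of index $1<\alpha\le2$, and put $\beta=\alpha-1$. It is recurrent and has jointly continuous local times (Boylan [9]), so we are in case (A).

Multiplying local time by $r$ corresponds to multiplying space by $r^{1/\beta}$ and time by $r^{\alpha/\beta}$. Together with Proposition 3.1 (i), this gives $R(x)=\kappa|x|^\beta$ for some $\kappa>0$. From now on, $c$ and $C$ denote positive constants which may depend on the process.

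**Theorem 5.1.** *For every strictly stable Lévy process of index $1<\alpha\le2$, almost surely,*
$$\lim_{t\to\infty}\frac{(\log t)(\log\log t)^{5+7/(\alpha-1)}}{t^{1/\alpha}}\,\underline V(t)=\infty\tag{5.2}$$
*and*
$$\liminf_{t\to\infty}\frac{\log t}{t^{1/\alpha}}\,\overline V(t)=0.\tag{5.3}$$
*In particular, (5.1) equals $\infty$ for $\gamma>1$ and $0$ for $\gamma\le1$, and the same holds with $\overline V$ in place of $\underline V$.*

**Remark 5.2.** For Brownian motion, (5.2) replaces the factor $(\log t)^{\gamma-1}$ of [5] by a power of $\log\log t$. We do not claim that this power is optimal, and we have not obtained an integral test.

For the proof we need an upper and a lower estimate at a single scale.

**Proposition 5.3.** *For all sufficiently small $\varepsilon>0$,*
$$P\big(B(1,[-\varepsilon,\varepsilon])\big)\le C\varepsilon\,(\log1/\varepsilon)^{3+7/\beta}.$$

*Proof.* Take $r=1$, $K=\log(1/\varepsilon)$ and $I=[-\varepsilon,\varepsilon]$. Then $\Delta(I)=\sqrt\kappa(2\varepsilon)^{\beta/2}$ and $N_k\le2^{2k/\beta}+1$. Hence $D(I)\le C\Delta(I)$. Put
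$$m=C_1\varepsilon K^{3/\beta},\qquad w=(100\kappa K^4)^{-1/\beta},\qquad J=\lfloor w/m\rfloor,\qquad A=\{m,2m,\dots,Jm\}.$$
Since $\rho_-=\kappa m^\beta$, condition (4.6) holds if $C_1$ is large enough.

For small $\varepsilon$ we have $2\le c\varepsilon^{-1}K^{-7/\beta}\le J\le e^K$. Moreover $\rho_+\le\kappa w^\beta=1/(100K^4)$ and $\rho_+/\rho_-\le J$. Thus (4.1) holds, and Corollary 4.5 gives the result. ∎

Let $\sigma=\inf\{t:L^*(t)=1\}$. Then $\mathcal V(\sigma)=\{X_{\sigma-}\}$. Indeed, if $x\ne X_{\sigma-}$, the path avoids a neighbourhood of $x$ during some interval $[\sigma-\eta,\sigma)$. Hence $L(\sigma,x)=L(\sigma-\eta,x)<1$.

**Proposition 5.4.** *There exist $c_0>0$ and $M\ge1$ such that*
$$P\big(c_0\le\sigma\le M,\ |X_{\sigma-}|\le\varepsilon\big)\ge\frac{\varepsilon}{6M},\qquad0<\varepsilon\le1.\tag{5.4}$$

*Proof.* By uniform continuity of $L$ on bounded time intervals, we may choose $M$ and then $c_0$ so that the event
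$$H=\Big\{\sigma\le M,\ |X_{\sigma-}|\le M,\ \sup_{s\le M,\ x\in\mathbb R}\{L(s+c_0,x)-L(s,x)\}<1\Big\}$$
has probability at least $1/2$. Cover $[-M,M]$ by at most $3M/\varepsilon$ closed intervals of length $\varepsilon$. One of them, say $I$, satisfies $P(H,\,X_{\sigma-}\in I)\ge\varepsilon/(6M)$.

On this event, consider $X'=X_{T_I+\cdot}-X_{T_I}$. We have $L(T_I,\cdot)=0$ on $I$. So discarding the path before $T_I$ leaves the local times on $I$ unchanged, and does not increase them elsewhere.

Therefore the time $\sigma'$ associated with $X'$ equals $\sigma-T_I$, and $|X'_{\sigma'-}|\le\varepsilon$. The definition of $H$ gives $c_0\le\sigma'\le M$. Since $X'$ has the same law as $X$, we obtain (5.4). ∎

*Proof of Theorem 5.1.* We begin with (5.2). Choose $p$ with
$$4+7/\beta<p<5+7/\beta-1/\alpha,$$
and put $\varepsilon_k=k^{-1}(\log k)^{-p}$. By scaling and Proposition 5.3, the events
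$$B\big(2^k,[-\varepsilon_k2^{k/\beta},\varepsilon_k2^{k/\beta}]\big)$$
have summable probabilities. By the Borel–Cantelli lemma, almost surely for large $t$,
$$\underline V(t)\ge c\,\Psi(L^*(t)),\qquad\text{where }\ \Psi(r)=\frac{r^{1/\beta}}{(\log r)(\log\log r)^p}.\tag{5.5}$$

Choose $c_1>0$ with $P(L^*(1)\le c_1)\le e^{-2}$. Divide $[0,2^j]$ into $n=\lceil\log j\rceil$ equal intervals. By independence of increments and scaling,
$$P\big(L^*(2^j)\le c_1(2^j/n)^{\beta/\alpha}\big)\le e^{-2n}\le j^{-2}.$$
Hence $L^*(t)\ge c(t/\log\log t)^{\beta/\alpha}$ almost surely for large $t$. As $\Psi$ is eventually increasing, (5.5) gives
$$\underline V(t)\ge\frac{c\,t^{1/\alpha}}{(\log t)(\log\log t)^{p+1/\alpha}}$$
for large $t$. This implies (5.2).

We turn to (5.3). For large $k$, put
$$t_k=(k!)^8,\qquad b_k=\frac{t_k-t_{k-1}}M,\qquad \eta_k=\frac1{k\log k\,\log\log k}.$$
The processes
$$X^{(k)}_s=b_k^{-1/\alpha}\big(X_{t_{k-1}+b_ks}-X_{t_{k-1}}\big),\qquad0\le s\le M,$$
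are independent copies of $(X_s)_{s\le M}$. Since $\sum\eta_k=\infty$, almost surely infinitely many of them realise the event in (5.4) with $\varepsilon=\eta_k$.

On the other hand, $E\sup_{s\le1}|X_s|<\infty$ because $\alpha>1$. By Markov's inequality and the Borel–Cantelli lemma, almost surely for large $k$,
$$\sup_{s\le t_{k-1}}|X_s|\le k^2t_{k-1}^{1/\alpha}\le\eta_kb_k^{1/\alpha}.$$

Take $k$ with both properties. Let $t=t_{k-1}+b_k\sigma^{(k)}$, where $\sigma^{(k)}$ is associated with $X^{(k)}$. The function $L(t,\cdot)-L(t_{k-1},\cdot)$ has a unique maximum point, which lies in $[-2\eta_kb_k^{1/\alpha},2\eta_kb_k^{1/\alpha}]$. The function $L(t_{k-1},\cdot)$ vanishes outside this interval. Thus $\overline V(t)\le2\eta_kb_k^{1/\alpha}$.

Since $c_0b_k\le t\le t_k$, we conclude that
$$t^{-1/\alpha}(\log t)\,\overline V(t)\le C\eta_k\,k\log k=\frac C{\log\log k}.$$
This proves (5.3). ∎

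### 5.3 The set of all most visited sites

**Corollary 5.5.** *Almost surely, $\bigcup_{t>0}\mathcal V(t)$ has Hausdorff and packing dimension zero.*

*Proof.* Let $\mathcal W$ be the union of the sets $\mathcal V(t)$ with $1\le L^*(t)\le2$. Let $I$ be a closed interval of length $\varepsilon$. Discarding the path before $T_I$, as in Proposition 5.4, shows that
$$P(\mathcal W\cap I\ne\emptyset)\le P\big(B(1,[-\varepsilon,\varepsilon])\big).$$
By Proposition 5.3, the expected number of dyadic intervals of length $2^{-k}$ which meet $\mathcal W\cap[-n,n]$ is at most $Cnk^{3+7/\beta}$ for large $k$. By the Borel–Cantelli lemma, $\mathcal W\cap[-n,n]$ has upper box dimension zero. Scaling and countable unions finish the proof. ∎

## 6 Most visited sites of general recurrent processes

### 6.1 Earlier results

Marcus [15] extended the escape result of [6] to a class of symmetric Lévy processes. Eisenbaum–Khoshnevisan [12] showed that points are polar for the most visited site of a large class of symmetric Markov processes. For simple random walk, the escape is due to Bass–Griffin [7] on $\mathbb Z$, and follows from Dembo–Peres–Rosen–Zeitouni [10] on $\mathbb Z^2$. Strong approximation carries the Brownian result to walks on $\mathbb Z$ with enough moments.

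### 6.2 Escape to infinity

**Theorem 6.1.** *For every Lévy process in case (A), $\underline V(t)\to\infty$ almost surely.*

For a random walk $S$ in discrete time, put $\xi(n,x)=\#\{0\le k\le n:S_k=x\}$. A most visited site at time $n$ is a point at which $\xi(n,\cdot)$ is maximal.

**Theorem 6.2.** *Let $S$ be any recurrent random walk on $\mathbb Z^d$ which is not constant. Almost surely, each site is a most visited site at only finitely many times. Equivalently, the most visited sites tend to infinity.*

Both proofs use the following choice of $A$.

**Lemma 6.3.** *In cases (A) and (B), let $r$ be large, $K=\log r$ and $J=\lfloor r/(500K^8)\rfloor$. There is a set $A$ with $J$ elements which satisfies (4.1) and $\rho_-\ge K^4$.*

*Proof.* Put $\rho=K^4$. By Proposition 3.1, $R$ goes from $0$ to $\infty$ along the positive first coordinate axis. It does so continuously in case (A), and with bounded increments in case (B). For large $r$, we may therefore choose points $y_1,\dots,y_J$ with
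$$2j\rho\le R(y_j)\le(2j+1)\rho.$$
By Proposition 3.1 (i), $\rho\le R(y_i-y_j)\le5J\rho$ for $i\ne j$. The set $A=\{y_1,\dots,y_J\}$ has the required properties. ∎

*Proof of Theorem 6.1.* Fix $I=[-n,n]$. Since $D(I)$ and $\Delta(I)$ are finite, the set of Lemma 6.3 satisfies (4.6) for large $r$. Corollary 4.5 gives
$$P(B(r,I))\le C(\log r)^{11}/r.$$
This is summable along $r=2^k$. Since $L^*(t)\to\infty$, almost surely $\mathcal V(t)\cap I=\emptyset$ for large $t$. ∎

*Proof of Theorem 6.2.* The points which a recurrent walk can reach form a subgroup of $\mathbb Z^d$. This subgroup is isomorphic to $\mathbb Z^{d'}$ for some $d'\ge1$. So we may assume that $S$ is irreducible.

If $y$ is a most visited site at time $n$, it remains one when the path before the first visit to $y$ is discarded. By the strong Markov property, it suffices to treat $y=0$.

Let $X$ be the process of case (B), and take $A$ and $K$ from Lemma 6.3. Let $\omega_i(x)$ be the holding time of $\Pi$ which corresponds to the $i$-th visit of $S$ to $x$. These variables are independent and standard exponential. If $s_n$ is the $(n+1)$-st jump time of $\Pi$, then
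$$L(s_n,x)=\sum_{i\le\xi(n,x)}\omega_i(x).$$

Put $\lambda=\sqrt{24rK}$. For $|\theta|\le1/2$ we have $E[e^{\theta(\omega_i(x)-1)}]\le e^{\theta^2}$. Doob's inequality with $\theta=\pm\lambda/(4r)$ gives, for large $r$,
$$P\Big(\max_{j\le2r}\Big|\sum_{i\le j}\omega_i(x)-j\Big|>\lambda\Big)\le2e^{-3K}.$$
Hence, outside an event of probability at most $2/r$, this maximum is at most $\lambda$ for every $x\in\Gamma\cup\{0\}$.

Suppose, outside that event, that $0$ is a most visited site at a time $n$ with $r\le\xi(n,0)\le3r/2$. For large $r$ we have $\lambda\le r/2$ and $2\lambda\le K\sqrt r\le\min_\Gamma a$. Therefore $r/2\le L(s_n,0)\le2r$, and for $x\in\Gamma$,
$$L(s_n,x)\le\xi(n,0)+\lambda\le L(s_n,0)+a(x).$$

By Theorem 4.1, the probability that such an $n$ exists is at most $C(\log r)^{11}/r$. This is summable along $r=(3/2)^k$. Since $\xi(n,0)\to\infty$, the Borel–Cantelli lemma completes the proof. ∎

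## 7 Appendix: Proof of Lemma 3.4

Put $Y_t(x)=L(t,x)\wedge b$. We first show that, for $x\ne y$ and $z>0$,
$$P\Big(\sup_t|Y_t(x)-Y_t(y)|>z\Big)\le2\exp\Big(-\frac{z^2}{4bR(x-y)}\Big).\tag{7.1}$$

Suppose that $Y_t(y)-Y_t(x)>z$, and put $s=Y_t(y)\le b$. Then $L(t,x)<s-z$. With the notation of Lemma 4.2, we have $Z^y_{s'}(x-y)\le L(t,x)$ for all $s'<s$. So $s'-Z^y_{s'}(x-y)>z$ for some $s'\le b$. Lemma 3.3, applied also with $x$ and $y$ exchanged, gives (7.1).

Write $\Delta=\Delta(I)$. Let $I_0=\{0\}$, and for $k\ge1$ let $I_k$ be the set of centres of a covering which realises $N_k$. Link each point of $I_{k+1}$ to a point of $I_k$ at distance at most $2^{-k}\Delta$ in the metric $\sqrt{R(x-y)}$. Put
$$z_k=2\sqrt b\,2^{-k}\Delta\,(\log N_{k+1}+k+u^2)^{1/2}.$$

By (7.1), the probability that $\sup_t|Y_t(x)-Y_t(y)|>z_k$ for some link $(x,y)$ between $I_{k+1}$ and $I_k$ is at most $2e^{-k-u^2}$. These probabilities sum to at most $4e^{-u^2}$. If none of these events occurs, then for all $t$ and all $x\in\bigcup_kI_k$,
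$$|Y_t(x)-Y_t(0)|\le\sum_{k\ge0}z_k\le2\sqrt b\,\{D(I)+(2+2u)\Delta\}\le8\sqrt b\,\{D(I)+u\Delta\}.$$

Since $R$ is continuous and positive away from $0$, the set $\bigcup_kI_k$ is dense in $I$. By continuity of $L$, the bound holds for all $x\in I$. ∎

## References

[1] F. Aurzada and S. Dereich. Universality of the asymptotics of the one-sided exit problem for integrated processes. *Ann. Inst. H. Poincaré Probab. Statist.* 49 (2013), 236–251.

[2] M. T. Barlow. Continuity of local times for Lévy processes. *Z. Wahrsch. Verw. Gebiete* 69 (1985), 23–35.

[3] M. T. Barlow. Necessary and sufficient conditions for the continuity of local time of Lévy processes. *Ann. Probab.* 16 (1988), 1389–1427.

[4] M. T. Barlow and J. Hawkes. Application de l'entropie métrique à la continuité des temps locaux des processus de Lévy. *C. R. Acad. Sci. Paris* 301 (1985), 237–239.

[5] R. F. Bass. The rate of escape of the most visited site of Brownian motion. *Electron. J. Probab.* 28 (2023).

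[6] R. F. Bass, N. Eisenbaum and Z. Shi. The most visited sites of symmetric stable processes. *Probab. Theory Related Fields* 116 (2000), 391–404.

[7] R. F. Bass and P. S. Griffin. The most visited site of Brownian motion and simple random walk. *Z. Wahrsch. Verw. Gebiete* 70 (1985), 417–436.

[8] J. Bertoin. *Lévy Processes.* Cambridge University Press, 1996.

[9] E. S. Boylan. Local times for a class of Markoff processes. *Illinois J. Math.* 8 (1964), 19–39.

[10] A. Dembo, Y. Peres, J. Rosen and O. Zeitouni. Thick points for planar Brownian motion and the Erdős–Taylor conjecture on random walk. *Acta Math.* 186 (2001), 239–270.

[11] N. Eisenbaum, H. Kaspi, M. B. Marcus, J. Rosen and Z. Shi. A Ray–Knight theorem for symmetric Markov processes. *Ann. Probab.* 28 (2000), 1781–1796.

[12] N. Eisenbaum and D. Khoshnevisan. On the most visited sites of symmetric Markov processes. *Stochastic Process. Appl.* 101 (2002), 241–256.

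[13] P. Erdős and P. Révész. On the favourite points of a random walk. In *Mathematical Structures, Computational Mathematics, Mathematical Modelling* 2, Sofia, 1984, 152–157.

[14] M. A. Lifshits and Z. Shi. The escape rate of favorite sites of simple random walk and Brownian motion. *Ann. Probab.* 32 (2004), 129–152.

[15] M. B. Marcus. The most visited sites of certain Lévy processes. *J. Theoret. Probab.* 14 (2001), 867–885.

[16] G. M. Molchan. Maximum of a fractional Brownian motion: probabilities of small values. *Comm. Math. Phys.* 205 (1999), 97–111.

[17] Z. Shi and B. Tóth. Favourite sites of simple random walk. *Period. Math. Hungar.* 41 (2000), 237–249.

[18] K. Yano, Y. Yano and M. Yor. On the laws of first hitting times of points for one-dimensional symmetric stable Lévy processes. *Séminaire de Probabilités XLII*, Lecture Notes in Math. 1979 (2009), 187–227. arXiv:0811.2046.
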